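\documentclass[twoside,reqno,12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[The Lorentzian Calder\'on problem]{The Lorentzian Calder\'on problem in the absence of null cut points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that exterior measurements for the linear wave equation determine a smooth time-dependent metric and a potential, up to the natural gauge, in a null convex region which has no null cut points and admits a pseudoconvex foliation. The foliation always exists when the region is compact. No analyticity, smallness, curvature bound or nonlinear term is required.
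\end{abstract}

\maketitle

\section{Introduction and statement of results}

Interactions of nonlinear waves were used in \cite{KLU} to recover the conformal class of a globally hyperbolic spacetime from local measurements. The idea was carried over to semilinear elliptic equations in \cite{FO}, \cite{LLLS}, and to partial boundary data in \cite{KU}. These works raise the question whether the nonlinearity is really needed. For elliptic equations, uniqueness of a smooth metric from linear measurements on an arbitrary boundary patch has recently been announced in \cite{OAI}. For hyperbolic equations the question is the Lorentzian Calder\'on problem: do linear waves determine a smooth metric which depends on time?

Here we give a positive answer under a Lorentzian analogue of the simplicity condition of integral geometry. Let $N$ be a connected manifold of dimension $1+n$, $n\ge 2$, and let $g$ be a smooth globally hyperbolic metric on $N$, of signature $(-,+,\dots,+)$, with non-compact Cauchy hypersurfaces. Null vectors are understood to be non-zero. We call a real function $\phi$ \emph{admissible} at $x$ if $d\phi(x)\ne0$ and
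\[
\nabla^2\phi(\xi,\xi)<0\quad\text{for all null }\xi\in T_xN\text{ with }d\phi(\xi)=0 .
\]
This is strict pseudoconvexity of the level set. It is an open condition which depends only on the conformal class of $g$. The unknown region is a closed set $K\subset N$, on which we impose the following conditions:
\begin{itemize}
\item[(i)] $K$ meets some smooth spacelike Cauchy hypersurface in a compact set, and there is $\psi\in C^\infty(N)$, admissible at each point of $K$, such that $K\cap\{\psi\le s\}$ is compact for all $s\in\R$;
\item[(ii)] each inextendible null geodesic meets $K$ in a compact segment, possibly empty or a single point, and no two points of this segment are conjugate along it or are joined by another causal geodesic.
\end{itemize}
A temporal function is admissible everywhere. Hence (i) holds automatically if $K$ is compact.

Let $q\in C^\infty(N;\R)$ and $P=\Box_g+q$, where $\Box_g=\operatorname{div}_g\nabla_g$. For $f\in C_c^\infty(N)$ the equation $Pu=f$ has unique solutions $u=G^\pm f$ supported in the causal future, respectively past, of $\supp f$. The measurements are made in $W=N\setminus K$ and are encoded in the source-to-solution map
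\[
\mathcal M_{g,q}f=(G^+f)|_W,\qquad f\in C_c^\infty(W).
\]
Our main result is the following.

\begin{thm}\label{thm_main}
Let $(g_1,q_1)$ and $(g_2,q_2)$ be as above and agree on $W$, including the time orientations. Assume that $K$ satisfies \emph{(i)} for each of the two metrics, and \emph{(ii)} for $g_1$. If $\mathcal M_{g_1,q_1}=\mathcal M_{g_2,q_2}$, then there are a diffeomorphism $\Theta:N\to N$ and a positive $c\in C^\infty(N)$, with $\Theta=\mathrm{Id}$ and $c=1$ on $W$, such that
\begin{equation}\label{eq_gauge}
\Theta^*g_2=c^{\frac4{n-1}}g_1,\qquad
\Theta^*q_2=c^{-\frac{n+3}{n-1}}(\Box_{g_1}c+q_1c).
\end{equation}
If $q_1=q_2=0$, then $c=1$, so that $\Theta$ is an isometry.
\end{thm}

Transformations of the form \eqref{eq_gauge} do not change the data, so the conclusion cannot be improved.

We next turn to boundary measurements. Let $\Omega\subset\R^n$ be a bounded convex domain with smooth boundary, $M=\R\times\overline\Omega$, and let $\eta$ be the Minkowski metric. Consider smooth pairs $(g,q)$ on $\R^{1+n}$ which equal $(\eta,0)$ outside $M$ and for which the slices $t=\mathrm{const}$ are spacelike. For $f\in C_c^\infty(\p M)$ let $u$ solve
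\[
\begin{cases}
Pu=0\quad\text{in } M,\\
u|_{\p M}=f,\qquad u=0\ \text{ for } t\ll0,
\end{cases}
\]
see \cite[Section 24.1]{Ho}, and set $\Lambda_{g,q}f=\p_\nu u|_{\p M}$.

\begin{thm}\label{thm_DN}
Let $(g_1,q_1)$, $(g_2,q_2)$ be two such pairs, satisfying one of the following assumptions.
\begin{itemize}
\item[(a)] Both pairs equal $(\eta,0)$ outside $K=[0,t_0]\times\overline\Omega$, and no two points of a null geodesic segment of $g_1$ in $K$ are conjugate along it or are joined by another causal geodesic.
\item[(b)] $\|g_j-\eta\|_{C^2(\R^{1+n})}\le\varepsilon_0$ for $j=1,2$, where $\varepsilon_0>0$ is a small constant depending only on $\Omega$.
\end{itemize}
If $\Lambda_{g_1,q_1}=\Lambda_{g_2,q_2}$, then \eqref{eq_gauge} holds, with $\Theta=\mathrm{Id}$ and $c=1$ outside $M$.
\end{thm}

\begin{rem}
In case \emph{(a)} there is no smallness assumption, and the cut point condition is imposed on one metric only. In case \emph{(b)} the coefficients are unknown at all times, and the potentials may be large. If $g_1=g_2$ in either theorem, then $q_1=q_2$, because in dimension at least three a conformal map which is the identity on an open set is the identity.
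\end{rem}

\begin{rem}
If $V(x,0)=0$, the first linearization of $\Box_gu+V(x,u)=f$ at zero is our equation with $q=\p_zV(x,0)$. Thus, under \emph{(i)} and \emph{(ii)}, the conformal class is determined whether or not the nonlinear part of $V$ vanishes. We do not recover the full generality of \cite{KLU}, where cut points are allowed and the observation set may be small.
\end{rem}

\begin{rem}
Several ideas in the proof come from earlier work. Points are identified by the values of solutions, as in the Poisson embedding \cite{LLS} and its conformal version \cite{CLLT}. From \cite{OAI} we take the plan of showing that the map between the two solution spaces is nearly local, and of deducing by interpolation an inequality $\delta\le C\delta^{3/2}$ for the discrepancy $\delta$. The detection of point sources by unique continuation outside a null cone is due to \cite{AFO1}, and we proceed along a convex foliation as in \cite{SUV}.

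There are two new steps. Unique continuation with respect to the position of the point source reduces matters to a thin neighborhood of the cone, and there pseudoconvex weights exist without any curvature condition (Lemma \ref{lem_weight} and Proposition \ref{prop_support}). This localizes the map only at the scale $\delta^{1/2}$, and a transport argument along light rays turns this weak localization into a superlinear estimate (Subsection \ref{sub_end}).
\end{rem}

We close with the earlier results on the linear problem. Time-independent metrics are determined by the boundary control method \cite{BK}, and metrics analytic in time were treated in \cite{Es}. This approach rests on the unique continuation theorem of \cite{Ta}, which fails for smooth time-dependent coefficients \cite{Al}. For such coefficients, a potential was recovered on a known background in \cite{St} for the Minkowski metric, and in \cite{AFO1}, \cite{AFO2} under curvature bounds and near the Minkowski metric. The last two papers use a finite time interval and different assumptions on the boundary, and are not contained in our results. The boundary jets and the lens relation of an unknown metric were obtained in \cite{SY}. In \cite{ORS} the Minkowski metric is distinguished from all its compactly supported globally hyperbolic perturbations, using much less data than we do. We are not aware of an earlier uniqueness theorem for smooth time-dependent metrics from linear measurements which is free of smallness, symmetry and curvature assumptions.

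\section{Proof of Theorem \ref{thm_main}}

\subsection{Solutions and points}

We write $J^\pm$ and $I^\pm$ for causal and chronological futures and pasts, and $J=J^+\cup J^-$. An index $j$ refers to $(g_j,q_j)$. We use the following facts about globally hyperbolic spacetimes, see \cite[Chapter 14]{ON}, \cite{BS}. The causal relation is closed, and $J^+(Q)\cap J^-(Q')$ is compact for compact $Q,Q'$. Inextendible causal curves leave every compact set. Causally related points are joined by a causal geodesic, and each point of $\p J^\pm(y)$ lies on a null geodesic through $y$. There is a smooth temporal function whose level sets are Cauchy hypersurfaces.

Let $\cS$ be the Fr\'echet space of smooth real solutions of $Pu=0$ on $N$. The Cauchy problem is well posed, $G^-$ is the transpose of $G^+$, and $E=G^+-G^-$ maps $C_c^\infty(N)$ onto the space $\cS^c$ of solutions with compactly supported Cauchy data \cite{BGP}. Singularities of solutions propagate along null bicharacteristics. Away from the diagonal, the wave front relation of $G^+$ consists exactly of the pairs of covectors on a common null bicharacteristic, the first being later than the second. Likewise, $\mathrm{WF}(E\delta_y)$ is the union of all null bicharacteristics passing over $y$. See \cite[Theorems 6.1.1 and 6.5.3]{DH}.

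The definition of admissibility gives:
\begin{itemize}
\item[(M)] if $\frac{d}{dr}\phi(\gamma(r))\le0$ at some point of a null geodesic $\gamma$, then $\phi$ decreases strictly along $\gamma$ from that point on, as long as it is admissible.
\end{itemize}
We use H\"ormander's uniqueness theorem \cite[Theorem 28.3.4]{Ho} in the following form.
\begin{itemize}
\item[(UC)] Let $L$ be a second order operator with smooth coefficients whose principal symbol is that of a Lorentzian metric, and let $u$ be a distribution with $Lu=0$. Then $\phi|_{\supp u}$ has no local minimum at a point where $\phi$ is admissible.
\end{itemize}
At such a minimum $u$ would be smooth, by (M) and propagation of singularities. For a real quadratic symbol the pseudoconvexity condition on complex covectors follows from the one on real covectors, so the cited theorem applies.

Put $U_s=W\cup\{\psi<s\}$ for $s\le\infty$.

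\begin{lem}\label{lem_basic}
Assume \emph{(i)}.
\begin{itemize}
\item[(a)] Every inextendible null geodesic meets $W$, and so does every component of $U_s$.
\item[(b)] A distribution solution of $Pu=0$ in $U_s$ which vanishes in $W$ is zero.
\item[(c)] Through each point $y$ passes an inextendible null geodesic which misses $I^+(y)$, and also one which misses $I^-(y)$.
\item[(d)] If $u(y)=a\,u(y')$ for some $a\ne0$ and all $u\in\cS$, then $y=y'$.
\end{itemize}
\end{lem}

\begin{proof}
Follow a null geodesic from $x\in K$ in a direction in which the derivative of $\psi$ is non-positive. By (M), it remains in the compact set $K\cap\{\psi\le\psi(x)\}$ until it reaches $W$. This proves (a). In (b), if $u\neq0$, then $\psi$ attains a minimum on $\supp u\subset K$, contrary to (UC).

Part (c) is Penrose's argument. Suppose that all null geodesics from $y$ enter $I^+(y)$. By compactness, they all do so before some Cauchy hypersurface $\Sigma$. Then $\Sigma$ misses $\p J^+(y)$, so $J^+(y)\cap\Sigma$ is non-empty, compact and open in $\Sigma$. This is impossible, since $\Sigma$ is connected and non-compact. The past case is the same.

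In (d) we have $E\delta_y=aE\delta_{y'}$, so every null geodesic through $y$ contains $y'$. Suppose that $y'\ne y$, say $y'\in J^+(y)$. Any point beyond $y'$ on such a geodesic is joined to $y$ by a broken null geodesic, and hence lies in $I^+(y)$. This contradicts (c).
\end{proof}

\begin{lem}\label{lem_T}
There is a topological isomorphism $T:\cS_1\to\cS_2$ such that $Tu=u$ on $W$. Moreover, $\cS_j^c$ is dense in $\cS_j$.
\end{lem}

\begin{proof}
We first show, omitting the index, that restriction embeds $\cS$ topologically into $C^\infty(W)$. This is a compactness--uniqueness argument as in \cite{BLR}. Let $\Sigma$ be the hypersurface in (i), and let $e(u)$ be the $H^1\times L^2$ norm of the Cauchy data of $u$ on a smooth compact neighborhood of $K\cap\Sigma$ in $\Sigma$. The solutions of locally finite energy which are smooth in $W$ form a Fr\'echet space under $e$ and the seminorms of $C^\infty(W)$. By Lemma \ref{lem_basic}(a) and propagation of singularities, this space is $\cS$. By the open mapping theorem, the two topologies agree.

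Suppose that $u_k\to0$ in $C^\infty(W)$ but $e(u_k)\not\to0$. After passing to a subsequence and normalizing, we may assume $e(u_k)=1$. Then $u_k$ is bounded in $C^\infty(N)$, and a further subsequence converges to a non-zero solution vanishing in $W$. This contradicts Lemma \ref{lem_basic}(b), and the embedding property follows.

Next, $EC_c^\infty(W)$ is dense in $\cS$. Indeed, if $\varphi\in\mathcal E'(N)$ annihilates it, then $E\varphi=0$ in $W$, hence in $N$. Thus $G^+\varphi=G^-\varphi$ has compact support, and $\varphi=PG^+\varphi$ annihilates $\cS$.

It follows that $\cS_j|_W$ is the closure of $\{E_jf|_W:f\in C_c^\infty(W)\}$ in $C^\infty(W)$. By the assumption and transposition, this set does not depend on $j$.
\end{proof}

Let $\cU$ be the open set of points near which there are a local diffeomorphism $\Theta$ into $N$ and a smooth non-vanishing function $c$ such that
\begin{equation}\label{eq_good}
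u=c\,(Tu)\circ\Theta\qquad\text{for all }u\in\cS_1 .
\end{equation}
By Lemma \ref{lem_basic}(d), $\Theta$ and $c$ are well defined on $\cU$, and $\Theta$ is injective. Clearly $W\subset\cU$, with $\Theta=\mathrm{Id}$ and $c=1$ there. From now on $\psi$ and $U_s$ refer to $g_1$.

\begin{lem}\label{lem_good}
Let $U=U_s\subset\cU$.
\begin{itemize}
\item[(a)] On $U$ we have $c>0$, \eqref{eq_gauge} holds, and $\Theta$ preserves the time orientation.
\item[(b)] Let $\gamma_j$ be inextendible null geodesics of $g_j$, and suppose that $\Theta$ maps an open arc of $\gamma_1\cap U$ into $\gamma_2$. Then $\Theta(\gamma_1\cap U)=\gamma_2\cap\Theta(U)$, and the causal order of these points is preserved.
\item[(c)] If $f\in C_c^\infty(U)$, then $\supp TE_1f\subset J_2(\Theta(\supp f))$.
\end{itemize}
\end{lem}

\begin{proof}
The operator $u\mapsto(\Theta^*P_2)(u/c)$ annihilates $\cS_1$. The $2$-jets of $\cS_1$ at a point $x$ fill the hyperplane $P_1u(x)=0$, so this operator is a function times $P_1$. Comparing principal parts gives $\Theta^*g_2=\omega g_1$, where $\omega>0$ since $n\ge2$. Comparing first order parts shows that $\omega^{(n-1)/2}c^{-2}$ is locally constant. Since each component of $U$ meets $W$, we obtain $c>0$, $\omega=c^{4/(n-1)}$, the claim on orientations, and
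\[
(\Theta^*P_2)(u/c)=c^{-\frac{n+3}{n-1}}P_1u\qquad\text{for all }u\in C^\infty(U).
\]
Taking $u=c$ completes the proof of (a).

For $f\in C_c^\infty(U)$ set $\tilde f=(c^{-\frac{n+3}{n-1}}f)\circ\Theta^{-1}$, so that $\Theta^*(\tilde f\,dV_{g_2})=cf\,dV_{g_1}$. We claim that
\begin{equation}\label{eq_green}
G_1^\pm f=c\,(G_2^\pm\tilde f)\circ\Theta\quad\text{in }U .
\end{equation}
Both sides solve $P_1u=f$ in $U$, so by Lemma \ref{lem_basic}(b) it suffices to prove equality in $W$. For $f\in C_c^\infty(W)$ this is our assumption and its transpose, and hence \eqref{eq_green} holds for such $f$. Transposing this special case gives equality in $W$ for all $f\in C_c^\infty(U)$, which proves the claim.

Comparing the wave front relations of the two sides of \eqref{eq_green} gives (b). Also $E_1f=E_2\tilde f$ in $W$, so $TE_1f=E_2\tilde f$, and (c) follows.
\end{proof}

Our goal is to prove that $\cU=N$. Suppose otherwise. By (i), $\psi$ attains its minimum $s$ on the closed set $N\setminus\cU\subset K$ at some point $x_0$. Then $U:=U_s\subset\cU$. In Subsections \ref{sub_coord}--\ref{sub_end} we show that $x_0\in\cU$, which is a contradiction.

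\subsection{Common coordinates}\label{sub_coord}

Take $x_k\to x_0$ with $\psi(x_k)<s$. By (ii), a null geodesic through $x_0$ has points of $W$ on both sides of $x_0$. Hence, for large $k$, the point $x_k$ lies on a null geodesic between points $z_k^-$ and $z_k^+$ which stay in a compact subset of $W$. By Lemma \ref{lem_good}(b), $\Theta x_k\in J_2^+(z_k^-)\cap J_2^-(z_k^+)$. After passing to a subsequence, $\Theta x_k\to y_0$.

Choose $u_*,u^0,\dots,u^n\in\cS_1^c$ such that their $1$-jets at $x_0$ are independent, the $1$-jets of their images under $T$ at $y_0$ are independent, and $u_*(x_0)$ and $Tu_*(y_0)$ are non-zero. By Lemma \ref{lem_T}, each requirement is the non-vanishing of a non-trivial polynomial in the choice, so they can be met together.

We use $x^\alpha=u^\alpha/u_*$ as coordinates near $x_0$, and $Tu^\alpha/Tu_*$ as coordinates near $y_0$. Taking linear combinations, we arrange that $x_0=0$ and that $dx^0$ is timelike for $g_1$. By \eqref{eq_good} at the points $x_k$, the coordinates of $y_0$ also vanish. Let $B$ be a small coordinate ball centered at $x_0$, and let $\iota$ send a point of $B$ to the point near $y_0$ with the same coordinates. The set $B^-=B\cap\{\psi<s\}$ is connected. By \eqref{eq_good}, the subset of $B^-$ where $\Theta=\iota$ is open. It is also closed and contains $x_k$ for large $k$. Therefore $\Theta=\iota$ on $B^-$.

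For $u\in\cS_1$ define functions on $B$ by
\[
\hat u=\frac u{u_*},\qquad \check u=\frac{Tu}{Tu_*}\circ\iota .
\]
The operator $P_1$ conjugated by $u_*$, and the operator $\iota^*P_2$ conjugated by $Tu_*\circ\iota$, annihilate $1,x^0,\dots,x^n$. They therefore have no lower order terms. After normalization we get
\[
L_1\hat u=0,\qquad L_2\check u=0,\qquad L_j=a_j^{\alpha\beta}\p_\alpha\p_\beta,\qquad a_j^{00}=1,
\]
where $a_1$ and $a_2$ are multiples of the inverses of $g_1$ and $\iota^*g_2$. On $B^-$ we have $\check u=\hat u$ and $a_1=a_2$. In particular $a_1-a_2$ is flat at $0$, which justifies the normalization of $a_2$ for small $B$. We write $p_j=a_j^{\alpha\beta}\xi_\alpha\xi_\beta$.

Fix $\varepsilon_1>0$ and $B$ so small that $\phi=\psi-s+\varepsilon_1|x|^2$ is admissible on $\overline B$ for both metrics. For small $h>0$ put
\[
B_h=B\cap\{\phi<h\},\qquad Y_h=B_h\setminus B^-.
\]
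Then $B_h$ is a neighborhood of $0$, and $0\in Y_h\subset\{\varepsilon_1|x|^2<h\}$. Below, $h$ is sufficiently small and constants $C$ do not depend on $h$ or on $y\in Y_h$. We record two properties.
\begin{itemize}
\item[(A)] A null bicharacteristic of $p_1$ or $p_2$ through a unit covector over $Y_h$ reaches $B^-$ in one of its two directions, in bounded time and without leaving $B_h$.
\item[(B)] For every small $r>0$ there is $h>0$ such that any solution of $L_2w=0$ in $\{|x|<r\}$ which vanishes in $B^-\cap\{|x|<r\}$ vanishes in $B_h\cap\{|x|<r\}$.
\end{itemize}
Property (A) follows from (M), since $x^0$ is strictly monotone along the curve and $Y_h$ is small. For (B) take $h=\varepsilon_1r^2/4$. The set $\supp w\cap\{\phi\le h\}$ lies in $\{|x|\le r/2\}$, so it is compact, and it is empty by (UC).

Fix a Cauchy temporal function $t$ for $g_1$, and let $\Sigma_y$ be its level set through $y$. By continuity of $T$ and energy estimates, there is an integer $l$ such that
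\begin{equation}\label{eq_order}
|\check u(y)|\le C\,\|\text{Cauchy data of $u$ on }\Sigma_y\|_{C^l},\qquad y\in B,
\end{equation}
whenever these data are supported in $B$. Set $m=l+4$.

Call a multi-index $\alpha$ \emph{reduced} if $\alpha_0\le1$. The equation $L_1\hat u=0$ expresses each derivative of $\hat u$ through reduced derivatives of the same or lower order. Finitely many reduced derivatives at $0$ can be prescribed at will with $u\in\cS_1^c$: solve the local Cauchy problem from $x^0=0$, and cut off the Cauchy data of the result on $\Sigma_{x_0}$.

Hence, after shrinking $B$, we can find a finite dimensional space $\cF\subset\cS_1^c$ and elements $u_{\alpha,y}\in\cF$, smooth in $y\in\overline B$, such that for reduced $\alpha,\beta$ of length at most $m+1$,
\begin{equation}\label{eq_dual}
\p^\beta\hat u_{\alpha,y}(y)=1\ \text{ if }\beta=\alpha,\qquad
\p^\beta\hat u_{\alpha,y}(y)=0\ \text{ otherwise}.
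\end{equation}
For $|\alpha|\le1$ we take $u_*$ and the functions $u^i-y^iu_*$. Thus
\begin{equation}\label{eq_affine}
\check u_{\alpha,y}=\hat u_{\alpha,y},\qquad|\alpha|\le1 .
\end{equation}
Fix a norm on $\cF$ and define the discrepancy
\[
\delta=\delta(h)=\sup\{\|\check u-\hat u\|_{C^3(B_h)}:u\in\cF,\ \|u\|\le1\}.
\]
Since $\check u-\hat u$ vanishes on $B^-$, we have $\delta(h)\to0$ as $h\to0$. The operator $L_2-L_1$ contains only reduced derivatives, and $(L_2-L_1)\hat u=-L_2(\check u-\hat u)$. By \eqref{eq_dual},
\begin{equation}\label{eq_metric}
\|a_1-a_2\|_{C^1(B_h)}\le C\delta .
\end{equation}

If $\delta(h)=0$ for some $h$, then $L_1=L_2$ near $0$. By (B), $\check u=\hat u$ on a fixed neighborhood of $0$ for all $u\in\cS_1$, so $x_0\in\cU$. It therefore remains to exclude the possibility that $\delta(h)>0$ for all $h>0$, which we now assume.

\subsection{Pseudoconvex weights near the null cone}

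This subsection concerns $g_1$ only. We identify $T_yN$ with $\R^{1+n}$, for $y$ near $x_0$, by a smooth orthonormal frame whose first vector is future directed. Put $\sigma(v)=-(v^0)^2+(v^1)^2+\dots+(v^n)^2$, and let $|v|$ be the Euclidean norm. Consider the unknown part of the null cone of $x_0$,
\[
\mathcal C=\{v:\ \sigma(v)=0,\ \exp_{x_0}v\text{ is defined and lies in }N\setminus U\}.
\]
Recall that $N\setminus U=K\cap\{\psi\ge s\}$ and $\psi(x_0)=s$. By (ii) and (M), $\mathcal C$ is star-shaped and
\begin{equation}\label{eq_inward}
d\psi_{x_0}(v)>0,\qquad v\in\mathcal C\setminus\{0\}.
\end{equation}
By (ii), each null geodesic from $x_0$ eventually enters the open set $W$ and stays there. Since the set of null directions is compact, $\mathcal C$ is compact.

By (ii), $\exp_{x_0}$ is injective and non-singular on $\mathcal C$. Hence $\mathcal C$ has a bounded open neighborhood $O_1$ such that $\exp_y$ is a diffeomorphism near $\overline{O_1}$ for all $y$ close to $x_0$. After shrinking $O_1$ we also have, for such $y$,
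\begin{equation}\label{eq_causal}
v\in O_1,\quad \exp_yv\in J_1(y)\quad\Longrightarrow\quad\sigma(v)\le0 .
\end{equation}
Otherwise there would be $y_k\to x_0$, $v_k\to v\in\mathcal C$ and $w_k$ with $\sigma(v_k)>0\ge\sigma(w_k)$ and $\exp_{y_k}v_k=\exp_{y_k}w_k$. The causal geodesics defined by $w_k$ stay in a compact set. Since no inextendible causal geodesic can do so, a subsequence of $w_k$ converges to some $w$ in the domain of $\exp_{x_0}$. Then $w=v$ by (ii), and so $w_k=v_k$ for large $k$, a contradiction.

We regard $v\in O_1$ as normal coordinates centered at $y$.

\begin{lem}\label{lem_weight}
There is $\lambda>0$ with the following property. Let $\ell$ be any linear form, let $\varepsilon>0$, and put
\[
\rho(v)=2-e^{\lambda|v|^2}+\ell(v).
\]
If $\tau>0$ is sufficiently small, uniformly for $y$ near $x_0$, then $\tau\rho-\sigma$ is admissible at every point of $O_1\cap\{\rho\ge\varepsilon\}$ where it vanishes.
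\end{lem}

\begin{proof}
Write $g=g_1$. The constants $C_0$, $C_1$ below do not depend on $\lambda$ or $\ell$, while the $O$-terms may. At a point as in the statement, $|v|^2\ge\sigma\ge\tau\varepsilon$. Since $|d\sigma|=2|v|$, we have $d(\tau\rho-\sigma)\ne0$ for small $\tau$.

Let $\xi$ be a null vector at $v$ with $|\xi|=1$ and $\xi\sigma=\tau\,\xi\rho$. Write $v=a\xi+v'$, where $v'$ is Euclidean orthogonal to $\xi$. The Gauss lemma gives $g(v,v)=\sigma$ and $2g(v,\xi)=\xi\sigma$. Therefore
\[
g(v',\xi)=\tfrac12\tau\,\xi\rho,\qquad g(v',v')=\tau(\rho-a\,\xi\rho).
\]
The form $g$ is positive definite on the vectors which are orthogonal to $\xi$ both for $g$ and for the Euclidean metric. By compactness,
\[
|v'|^2\le C_0\big(g(v',v')+C_0\,g(v',\xi)^2\big).
\]
In particular $|v'|=O(\tau^{1/2})$, and $a\,\xi\rho=v\cdot\p\rho+O(\tau^{1/2})$. The linear form $\ell$ cancels in $\rho-v\cdot\p\rho$, and
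\[
\rho-v\cdot\p\rho=2+(2\lambda|v|^2-1)e^{\lambda|v|^2}\le b:=(1+2\lambda|v|^2)e^{\lambda|v|^2}.
\]
We conclude that
\begin{equation}\label{eq_vprime}
|v'|^2\le C_0\tau b+O(\tau^{3/2}).
\end{equation}

In normal coordinates $\nabla\sigma=2v\cdot\p$, so $\nabla^2\sigma=2g+S$ with $S=v\cdot\p g$. Here $S=O(|v|^2)$, and $S(v,\cdot)=0$ by the Gauss lemma. The Christoffel symbols satisfy $\Gamma=O(|v|)$ and $\Gamma(v,v)=0$. The component of $\xi$ Euclidean orthogonal to $v$ has length $|v'|/|v|$. Hence
\[
|\nabla^2\sigma(\xi,\xi)|\le C_1|v'|^2,\qquad|\Gamma(\xi,\xi)|\le C_1|v'|.
\]
Since $a^2=|v|^2-|v'|^2$, the second bound gives
\[
\nabla^2\rho(\xi,\xi)=-2\lambda(1+2\lambda a^2)e^{\lambda|v|^2}+O(|v'|)=-2\lambda b+O(\tau^{1/2}).
\]
Together with \eqref{eq_vprime}, this yields
\[
\nabla^2(\tau\rho-\sigma)(\xi,\xi)\le(C_0C_1-2\lambda)\tau b+O(\tau^{3/2}).
\]
As $b\ge1$, it suffices to take $\lambda=C_0C_1$.
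\end{proof}

We take $\ell=\kappa\,d\psi_{x_0}$. By \eqref{eq_inward} and $\rho(0)=1$, we can fix $\kappa$ so large that $\rho>0$ on $\mathcal C$. This is where we use that each null geodesic through $x_0$ enters the known region immediately on one side.

Since $\mathcal C$ is compact and star-shaped, its radial function is upper semicontinuous. Approximating it from above, we find a continuous $r>0$ on the unit sphere such that
\[
O=\{0\}\cup\{v\ne0:|v|<r(v/|v|)\}
\]
satisfies $\mathcal C\subset O$ and $\overline O\subset O_1\cap\{\rho>0\}$.

\subsection{The support of the transferred point source}

For $y\in B$ define a distribution $k_y$ on $N$ by
\[
\langle k_y,f\rangle=(TE_1f)(\iota y),\qquad f\in C_c^\infty(N).
\]
Since $E_1P_1=0$ on $C_c^\infty(N)$, we have $P_1k_y=0$. By Lemma \ref{lem_good}(c),
\begin{equation}\label{eq_known}
\Theta(U\cap\supp k_y)\subset J_2(\iota y).
\end{equation}

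\begin{prop}\label{prop_support}
\emph{(a)} If $Q$ is compact and disjoint from $J_1(x_0)$, then $Q\cap\supp k_y=\emptyset$ for all $y\in Y_h$, provided that $h$ is small.

\emph{(b)} For small $h$ and $y\in Y_h$, we have $\sigma\le C\delta$ on
\[
A_y=\{v\in\overline O:\exp_yv\in\supp k_y\}.
\]
\end{prop}

\begin{proof}
(a) Some neighborhood $X$ of $Q$ is causally unrelated to a ball $\{|x|<r_0\}$. If $f\in C_c^\infty(X)$ and $u=E_1f$, then $u=0$ in this ball, so $\check u=0$ in its intersection with $B^-$. By (B), $\check u=0$ on $Y_h$, with $h$ independent of $f$. Hence $k_y=0$ in $X$.

(b) We first estimate $\sigma$ on $A_y\cap\p O$, and then use Lemma \ref{lem_weight}. Let
\[
S^\pm=\{v\in\p O:\sigma(v)=0,\ \pm v^0>0\}.
\]
These sets are disjoint from $\mathcal C$, so $\exp_{x_0}S^\pm\subset U$. For a small fixed $\varepsilon_2>0$ and $0\le\beta<\varepsilon_2$, put
\[
Z^\pm_\beta=\Big\{v:\ \pm v^0>0,\ \ \beta<\frac{\sigma(v)}{|v|^2}<\varepsilon_2,\ \ \big||v|-r(v/|v|)\big|<\varepsilon_2\Big\}.
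\]
These sets are connected, because $n\ge2$. Their closures lie in $O_1$ and are mapped into $U$ by $\exp_y$, for $y$ near $x_0$. Write $e_y=\Theta\circ\exp_y$. We claim that
\begin{equation}\label{eq_claim}
e_y(Z^\pm_{C\delta})\cap J_2(\iota y)=\emptyset,\qquad y\in Y_h .
\end{equation}

Suppose that $v\in Z_0^\pm$ and that $e_y(v)$ lies on a null geodesic of $g_2$ through $\iota y$. Follow the corresponding bicharacteristic of $p_2$ from $y$ into $B^-$, as in (A), and then follow the bicharacteristic of $p_1$ back for the same time. By \eqref{eq_metric} and Gronwall's inequality, we arrive at a point $y'$ with $|y'-y|\le C\delta$. By Lemma \ref{lem_good}(b), $\exp_yv$ lies on this null geodesic of $g_1$ through $y'$. Writing $\exp_yv=\exp_{y'}\tilde v$, we have $|\tilde v-v|\le C\delta$, and $\sigma(\tilde v)\le0$ by \eqref{eq_causal}. Thus $\sigma(v)\le C\delta$.

Consequently, for a suitable $C$, the connected set $e_y(Z^+_{C\delta})$ misses the boundaries of $J_2^\pm(\iota y)$. So it is contained in $I_2^+(\iota y)$, or contained in $I_2^-(\iota y)$, or disjoint from $J_2(\iota y)$. Since $x_0\in Y_h$ for all $h$ and $\delta(h)\to0$, the same three alternatives hold for $e_{x_0}(Z_0^+)$ and the point $y_0$. We exclude the first two.

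Suppose that $e_{x_0}(Z_0^+)\subset I_2^+(y_0)$. Each point of $\exp_{x_0}S^+$ is the future endpoint of a short timelike curve in $U$ starting in $\exp_{x_0}Z_0^+$. Hence $e_{x_0}(S^+)\subset I_2^+(y_0)$. On the other hand, by (M), each null geodesic of $g_2$ through $y_0$ enters $\iota(B^-)$ immediately on one side, and there it corresponds to a null geodesic of $g_1$ through $x_0$. By Lemma \ref{lem_good}(b) it meets $e_{x_0}(S^+)$. This contradicts Lemma \ref{lem_basic}(c).

Suppose next that $e_{x_0}(Z_0^+)\subset I_2^-(y_0)$. Then $e_{x_0}(S^+)\subset J_2^-(y_0)$. For $v\in S^+$ and large $k$, Lemma \ref{lem_good}(b) gives $e_{x_k}(v)\in J_2^+(\Theta x_k)$, and in the limit $e_{x_0}(v)\in J_2^+(y_0)$. Thus $e_{x_0}(S^+)=\{y_0\}$, although $e_{x_0}$ is injective. This is again a contradiction.

The third alternative therefore holds at $x_0$. Fix $v\in Z_0^+$. Since the causal relation is closed, for small $h$ and $y\in Y_h$ we have $e_y(v)\notin J_2(\iota y)$, and also $v\in Z^+_{C\delta}$. So the third alternative holds at $y$. The sets $Z^-_\beta$ are treated in the same way, and \eqref{eq_claim} is proved.

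Now let $\tau$ be the maximum of $\sigma/\rho$ on the compact set $A_y$. We may assume that $A_y\ne\emptyset$ and $\tau>0$. By (a) and \eqref{eq_causal}, $\tau$ is as small as we please when $h$ is small, uniformly in $y\in Y_h$. If the maximum were attained in $O$, then $\tau\rho-\sigma$ would have a local minimum on $\supp k_y$, contrary to Lemma \ref{lem_weight} and (UC). It is therefore attained at some $v\in\p O$. As $\tau$ is small, $v$ belongs to $Z_0^+\cup Z_0^-$. By \eqref{eq_known} and \eqref{eq_claim}, $\sigma(v)\le C\delta$. Hence $\tau\le C\delta$, which proves (b).
\end{proof}

The proposition says that $T$ is local at the scale $\delta^{1/2}$, in the following sense.

\begin{lem}\label{lem_local}
Let $y\in Y_h$, and let $u\in\cF$ have vanishing derivatives at $y$ of all orders up to $m$. Then $|\check u(y)|\le C\delta^2\|u\|$.
\end{lem}

\begin{proof}
The Cauchy data of $u$ on $\Sigma_y$ are supported in a fixed compact set $Q$. Since $\Sigma_{x_0}\cap J_1(x_0)=\{x_0\}$, Proposition \ref{prop_support}(a) shows that $\supp k_y\cap\Sigma_y\cap Q$ is close to $x_0$ when $h$ is small. Near $y$ we have $\sigma\ge|v|^2/C$ on the spacelike hypersurface $\Sigma_y$. By Proposition \ref{prop_support}(b), this set therefore lies within the distance $R=C\delta^{1/2}$ of $y$.

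Multiply the Cauchy data of $u$ by a standard cutoff which equals $1$ within the distance $2R$ of $y$ and vanishes beyond the distance $3R$. Let $w\in\cS_1^c$ be the solution with the new data. By Taylor's formula and \eqref{eq_order},
\[
|\check w(y)|\le CR^{m-l}\|u\|\le C\delta^2\|u\|.
\]
The Cauchy data of $u-w$ have compact support disjoint from $\supp k_y$. Let $\chi(t)$ be a smooth function passing from $0$ to $1$ in a short interval around $t(y)$, and put $f=P_1(\chi(u-w))$. Then $u-w=E_1f$. By finite speed of propagation, $\supp f$ is disjoint from $\supp k_y$ if the interval is short enough. Thus $T(u-w)(\iota y)=0$, that is, $\check u(y)=\check w(y)$.
\end{proof}

\subsection{End of the proof}\label{sub_end}

Let $\cI$ be the set of all $a\in C^\infty(\overline B)$ such that, for every $\theta<2$,
\[
\sup_{B_h}|a|=O(\delta(h)^\theta)\quad\text{as }h\to0 .
\]
This is an ideal. The sets $B_h$, for small $h$, satisfy a uniform interior cone condition. So for every $k\ge2$ the interpolation inequality
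\[
\sup_{B_h}|\p a|\le C_k\Big(\sup_{B_h}|a|\Big)^{1-1/k}\|a\|_{C^k(\overline B)}^{1/k}
\]
holds uniformly in $h$. Hence $\cI$ is closed under differentiation.

For reduced $\alpha$ with $|\alpha|\le m$, set
\[
d_\alpha(y)=(\check u_{\alpha,y}-\hat u_{\alpha,y})(y),\qquad D=\sum_\alpha d_\alpha\p^\alpha .
\]
The functions $d_\alpha$ are smooth, independent of $h$, and zero on $B^-$. By \eqref{eq_affine}, $d_\alpha=0$ for $|\alpha|\le1$. If $u\in\cF$, then $u-\sum_{|\alpha|\le m}\p^\alpha\hat u(y)\,u_{\alpha,y}$ has vanishing derivatives at $y$ up to order $m$. Applying Lemma \ref{lem_local} to this solution gives
\begin{equation}\label{eq_D}
\check u-\hat u-D\hat u\in\cI,\qquad u\in\cF .
\end{equation}

The equations $L_1\hat u=L_2\check u=0$ imply
\[
(L_2-L_1)\hat u+L_1(\check u-\hat u)=-(L_2-L_1)(\check u-\hat u).
\]
By \eqref{eq_metric}, the right hand side is $O(\delta^2)$ on $B_h$. Using \eqref{eq_D}, we obtain
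\[
\mathcal R\hat u\in\cI\quad\text{for }u\in\cF,\qquad\text{where}\quad\mathcal R=L_2-L_1+[L_1,D].
\]
Since $a_1^{00}=1$, we can write $\mathcal R=\mathcal QL_1+\mathcal R'$, where $\mathcal Q$ is a differential operator and $\mathcal R'$ contains only reduced derivatives of order at most $m+1$. Then $\mathcal R'\hat u\in\cI$ for $u\in\cF$. By \eqref{eq_dual}, all coefficients of $\mathcal R'$ belong to $\cI$.

We now prove that $d_\alpha\in\cI$, by downward induction on $i=|\alpha|$. Let $2\le i\le m$, and suppose that this is known for $|\alpha|>i$. Put
\[
d_{(i)}(y,\xi)=\sum_{|\alpha|=i}d_\alpha(y)\xi^\alpha .
\]
Commutation with $L_1$ and division by $L_1$ preserve the class of operators with coefficients in $\cI$. The operator $L_2-L_1$ has order $2<i+1$. Therefore, modulo $\cI$, the part of order $i+1$ of $\mathcal R'$ is the remainder of $H_{p_1}d_{(i)}$ upon division by $p_1$, where $H_{p_1}$ is the Hamilton vector field. It follows that, for every $\theta<2$,
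\[
H_{p_1}d_{(i)}(y,\xi)=O(\delta^\theta)\quad\text{for }y\in B_h,\ \ p_1(y,\xi)=0,\ \ |\xi|\le C .
\]
We integrate along the bicharacteristics in (A), starting in $B^-$, where $d_{(i)}=0$. This gives $d_{(i)}=O(\delta^\theta)$ on bounded null covectors over $B_h$.

Write $\xi=(\xi_0,\xi')$. The polynomial $d_{(i)}$ is affine in $\xi_0$, and for $|\xi'|=1$ the equation $p_1=0$ has two real roots $\xi_0$, which are uniformly separated. Hence both coefficients of this affine function are $O(\delta^\theta)$ on $|\xi'|=1$. Thus $d_\alpha\in\cI$ for $|\alpha|=i$, and the induction is complete.

By \eqref{eq_D}, $\check u-\hat u\in\cI$ for all $u\in\cF$. The same is true of its derivatives, and $\cF$ has finite dimension. By the definition of $\delta$,
\[
\delta(h)\le C\delta(h)^{3/2}\quad\text{for all small }h .
\]
This is incompatible with $0<\delta(h)\to0$. We have shown that $x_0\in\cU$, and hence that $\cU=N$.

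By Lemma \ref{lem_good}(a), $\Theta:N\to N$ is an injective local diffeomorphism satisfying \eqref{eq_gauge}. To see that it is onto, let $\gamma_2$ be an inextendible null geodesic of $g_2$ through a given point. It meets $W$, and there it coincides with a piece of an inextendible null geodesic $\gamma_1$ of $g_1$. Then $\Theta\gamma_1$ is an arc of $\gamma_2$. By (ii), both ends of $\gamma_1$ lie in $W$, where $\Theta=\mathrm{Id}$, and they leave every compact set. Hence $\Theta\gamma_1=\gamma_2$, and $\Theta$ is onto.

Finally, if $q_1=q_2=0$, then $\Box_{g_1}(c-1)=0$ by \eqref{eq_gauge}, and $c=1$ by Lemma \ref{lem_basic}(b). This proves Theorem \ref{thm_main}.

\section{Proof of Theorem \ref{thm_DN}}

In both cases $t$ is a Cauchy temporal function for $g_1$ and $g_2$ on $N=\R^{1+n}$. Put $W_0=N\setminus M$. We first show that
\begin{equation}\label{eq_ext}
G_1^+f=G_2^+f\quad\text{in }W_0,\qquad f\in C_c^\infty(W_0).
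\end{equation}
Let $u_1=G_1^+f$, and let $u_2$ solve $P_2u_2=0$ in $M$, with $u_2=u_1$ on $\p M$ and $u_2=0$ for $t\ll0$. By causality, the equality of the Dirichlet--to--Neumann maps extends to boundary values vanishing for $t\ll0$. So $\p_\nu u_2=\p_\nu u_1$ on $\p M$. The function equal to $u_2$ in $M$ and to $u_1$ in $W_0$ is therefore a weak solution of $P_2u=f$ which vanishes for $t\ll0$. It equals $G_2^+f$, and \eqref{eq_ext} follows.

In case (a), let $W=N\setminus K$. On $W\times W$ the kernel of $G_1^+-G_2^+$ solves the free wave equation in each variable, and it vanishes on $W_0\times W_0$. By Holmgren's theorem, a free wave in $\{t<0\}$ or in $\{t>t_0\}$ which is supported in $M$ is zero. Applying this in each variable in turn, we get $\mathcal M_{g_1,q_1}=\mathcal M_{g_2,q_2}$.

Condition (i) holds for both metrics with $\psi=t$. Each null geodesic leaves the compact set $K$ in both directions. Outside $K$ it is a straight line, so it cannot return to the convex set $K$. Together with the assumption on cut points, this gives (ii) for $g_1$, and Theorem \ref{thm_main} applies.

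In case (b), take $K=M$, so that \eqref{eq_ext} is the equality of the data. Fix $x_*\notin\overline\Omega$ and put
\[
\psi(t,x)=\sqrt{1+t^2}-|x-x_*|^2 .
\]
The sets $K\cap\{\psi\le s\}$ are compact, and $d\psi$ is bounded and non-zero on $K$. The Euclidean Hessian of $\psi$ is bounded, and its value on $(1,\omega)$ is at most $-1$ when $|\omega|=1$. Hence (i) holds for both metrics if $\varepsilon_0$ is small.

Let $R_0=100(1+\operatorname{diam}\Omega)$. For small $\varepsilon_0$, the map $\exp_y$ of $g_1$ is as close as we please to $v\mapsto y+v$ in $C^1(\{|v|\le R_0\})$, uniformly in $y$. It is therefore injective and non-singular on this ball. Every null geodesic leaves $K$ within the time $2\operatorname{diam}\Omega$, and by convexity it does not return. Any causal geodesic joining two points of such a segment, parametrized on $[0,1]$, has its initial velocity in the ball $\{|v|\le R_0\}$. Thus (ii) holds, and Theorem \ref{thm_main} completes the proof.

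\end{document}
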